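\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{Symmetries of jets and the elimination of higher singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega$ be an open contact invariant class of singularities of finite order
and bounded corank. We determine when all maps with singularities in $\Omega$ can
be approximated, in each $C^s$-topology, by maps whose singularities have
codimension bounded independently of the dimensions of the manifolds. This happens
if and only if every jet in $\Omega$ which is symmetric under a $p$-toral group
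extends to a finitely determined germ with the same symmetry. The proof rests on a
$C^s$-dense homotopy principle and on the Segal conjecture. We list all
Thom--Boardman classes in which higher singularities can be eliminated, by
approximation or by homotopy. We also show that singularities of bounded
codimension suffice for families of maps between fixed manifolds, whatever the
number of parameters.
\end{abstract}

\section*{Introduction}

Let $f:N\to P$ be a smooth map of a compact $n$-manifold, possibly with boundary,
into a $p$-manifold. We fix $\ell=p-n$ and allow $n$ to be arbitrary. We measure a
germ $\eta:(\R^n,0)\to(\R^p,0)$ by its extended contact codimension
\[
\tau(\eta)=\dim_{\R}\ \mathcal{E}^p/\bigl(d\eta(\mathcal{E}^n)
+(\eta_1,\dots,\eta_p)\mathcal{E}^p\bigr),\qquad
\mathcal{E}=\R[[x_1,\dots,x_n]],
\]
and call $\eta$ \emph{finite} if $\tau(\eta)<\infty$. This is finite determinacy
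for the contact group $\mathcal K$. The function singularities $A_k$, $D_k$, $E_k$
and their unfoldings have $\tau=k$. Let $\tau(f)$ be the supremum of $\tau$ over
the germs of $f$. A generic map has $\tau(f)<\infty$, but the bound given by
transversality grows with $n$. We ask when the higher singularities can be
eliminated, so that a bound independent of $n$ holds.

Ando proved in [An1] a homotopy principle for maps with singularities of types $A$,
$D$ and $E$, and deduced that $D_k$ $(k\ge6)$, $E_7$ and $E_8$ can be removed from
such maps by a homotopy when $n-p$ is even. A question of the same kind for Morin
maps is the conjecture of Chess [Ch], studied by Sadykov [Sa]. The homotopy
principle was later extended to Thom--Boardman classes [An2] and to all open
$\mathcal K$-invariant classes containing the folds [An3]. It turns each
elimination problem into a lifting problem. It does not tell us which of these
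lifting problems are solvable, and it gives no control of derivatives. For families
of functions, Igusa [I] and Eliashberg and Mishachev [EM] showed that $A_1$ and
$A_2$ suffice. Vassiliev [V] computed the homology of spaces of maps which avoid
singularities whose codimension exceeds the dimension of the source by at least two.

By a \emph{class of order} $r$ we mean a sequence $\Omega$ of open
$\mathcal K$-invariant sets $\Omega(k)\subset J^r(k,k+\ell)$ such that
$z\in\Omega(k)$ if and only if $z\times id_{\R}\in\Omega(k+1)$, and such that the
kernel rank is bounded on $\Omega$. A germ, or a jet of higher order, lies in
$\Omega$ if its $r$-jet does. An \emph{$\Omega$-map} is a map all of whose germs
lie in $\Omega$. We call a compact Lie group \emph{prime-toral} if its identity
component is a torus and the number of its components is a power of a prime,
possibly $1$. These are the groups usually called $p$-toral; the letter $p$ is
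otherwise occupied here.

Our main result says that symmetry is the only obstruction.

\begin{theorem}\label{main}
For a class $\Omega$ of order $r$ the following are equivalent.

$(\mathrm A)$ For every $s$ there is a number $c$ such that every $\Omega$-map, in
every dimension, is a $C^s$-limit of maps $g$ with $\tau(g)\le c$.

$(\mathrm S)$ Whenever a prime-toral group $\Gamma$ acts orthogonally on $\R^k$ and
$\R^{k+\ell}$, every $\Gamma$-equivariant jet of order $\ge r$ lying in $\Omega$ is
the jet of a $\Gamma$-equivariant finite germ.
\end{theorem}

One ingredient is the following homotopy principle. It preserves any given number
of derivatives, and the loss in it does not depend on $n$.

\begin{theorem}\label{hp}
Let $R\ge s\ge1$ and $\kappa\ge0$. There is a number $c=c(\ell,\kappa,R)$ with the
following property. Suppose that $f:N\to P$ has kernel rank $\le\kappa$ and that
$j^sf$ lifts to a continuous section $t$ of $J^R(N,P)$ with $\tau(t(x))<R$ for all
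$x$. Then $f$ is a $C^s$-limit of maps $g$ with $\tau(g)\le c$.
\end{theorem}

In a family of maps between fixed manifolds no symmetry is forced. We obtain an
analogue of Igusa's theorem for arbitrary targets.

\begin{theorem}\label{fam}
For all $k,l,s$ there is a number $c$ with the following property. Let $M$ be a
closed $k$-manifold, $P$ an $l$-manifold and $T$ a compact manifold of any
dimension. Then every smooth family $F:T\times M\to P$ is a $C^s$-limit of families
$G$ with $\tau(G_t)\le c$ for all $t\in T$.
\end{theorem}

Let $\Omega^I$ be the class of jets whose Boardman symbol [Bo] is $\le I$ in the
lexicographic order. Put $d=\max(1,n-p+1)$. For these classes we settle the
elimination problem for homotopies as well.

\begin{theorem}\label{board}
The following are equivalent.

$(1)$ $\Omega^I$ satisfies $(\mathrm A)$.

$(2)$ There is a number $c$ such that every $\Omega^I$-map, in every dimension, is
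homotopic to a map $g$ with $\tau(g)\le c$.

$(3)$ Either $\Omega^I$ is contained in some $\Omega^{(d,1,\dots,1,0)}$, or $n-p$
is positive and odd and $\Omega^I\subset\Omega^{(d,2,1)}$.
\end{theorem}

In the first case of (3) there is nothing to eliminate. The class
$\Omega^{(d,2,1)}$ contains all $A_k$, $D_k$, $E_k$ and infinitely many families
with moduli. For the simple singularities we have the following complement to
[An1, Theorem 0.2].

\begin{theorem}\label{ade}
Let $n>p\ge2$ and let $N$ be closed.

$(1)$ Let $n-p$ be odd. For every $s$ there is $c=c(n-p,s)$ such that a map with
only singularities of types $A$, $D$ and $E$ is a $C^s$-limit of maps with only
$A_k$, $D_k$ $(k\le c)$, $E_6$, $E_7$ and $E_8$.

$(2)$ For either parity of $n-p$, a map with only singularities of types $A$ and
$D$ is homotopic to a map with only $A_k$ $(k\ge1)$ and $D_4$.
\end{theorem}

We do not estimate the numbers $c$. For classes other than $\Omega^I$, we do not
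claim that (S) is necessary for elimination by an arbitrary homotopy.

Several ideas are borrowed. Working along a transverse skeleton goes back to
Thurston [Th], and rapid oscillations are the basic device of convex integration
[G]. Lemma \ref{tel} follows the constructions of actions without fixed points by
Conner and Floyd [CF] and Oliver [O]. Lemma \ref{bu} is a Borsuk--Ulam theorem of
the kind derived from the Segal conjecture by Bartsch, Clapp and Puppe (see [Ba]).
Rim\'anyi [Ri] used symmetric germs to determine Thom polynomials, and Roberts [Ro]
studied when finite determinacy is generic among equivariant germs.

Section 1 fixes notations. Section 2 contains two perturbation lemmas, from which
Theorems \ref{hp} and \ref{fam} are deduced in Section 3. In Section 4 we construct
formal solutions by induction on the structure group. Theorems \ref{main},
\ref{board} and \ref{ade} are proved in Sections 5, 6 and 7.

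\section{Notations}

For Euclidean spaces $V$, $W$, we identify $J^R(V,W)$ with the space of polynomial
maps of degree $\le R$ without constant term. Thus $J^R=J^s\oplus T^{s,R}$, where
$T^{s,R}$ consists of the terms of degrees $s+1,\dots,R$. We call the elements of
$T^{s,R}$ \emph{tails}, and write $\pi_s$ for the projection onto $J^s$. The same
notation is used for vector bundles. Put
\[
B^R=\{z\in J^R(V,W):\tau(z)\ge R\}.
\]
Let $M$ be the module in the definition of $\tau(\eta)$ and $\mathfrak m$ the
maximal ideal of $\mathcal E$. By Nakayama's lemma, $\tau(\eta)<R$ if and only if
$\dim M/\mathfrak m^RM<R$. This gives the first of the following facts. For the
other two, Tougeron's theorem and the geometric criterion, see [W].

(F1) The condition $\tau(\eta)<R$ depends only on $j^R\eta$. The set $B^R$ is
algebraic and $\mathcal K$-invariant, and $\pi_R(B^{R+1})\subset B^R$.

(F2) The codimension of $B^R$ tends to infinity with $R$.

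(F3) A polynomial germ $\eta$ is finite if and only if its complexification is a
submersion at all points of $\eta^{-1}(0)\setminus\{0\}$ near $0$.

Let $V=K\oplus K'$ and $W=Q\oplus Q'$. Let $\eta=(a,b)$ be a germ such that the
block $K'\to Q'$ of $d\eta_0$ is invertible. Solve $b(v,\psi(v))=0$ for a germ
$\psi:K\to K'$, and define the \emph{reduction}
\[
\rho(\eta):K\to Q,\qquad\rho(\eta)(v)=a(v,\psi(v)).
\]
Then $\eta$ is $\mathcal K$-equivalent to $\rho(\eta)\times id$. Hence $\eta$ and
$\rho(\eta)$ have the same $\tau$ and lie in the same classes. The jet
$j^R\rho(\eta)$ is a smooth function of $j^R\eta$, and
\begin{equation}\label{add}
\rho(\eta+h\circ\pr_K)=\rho(\eta)+h\qquad\text{for every germ }h:K\to Q.
\end{equation}

Given $f:N\to P$, we extend it over an open collar of $\partial N$, so thin that
all open conditions persist, and work in this enlarged manifold. Choose Riemannian
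metrics. For a map $g$ close to $f$, let $g_x$ be the germ
$\exp_{f(x)}^{-1}\circ g\circ\exp_x$ minus its value at $0$. In this way $j^Rg$
becomes a section of the fixed vector bundle $J^R(TN,f^*TP)$.

Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $df^*df$, and put
$\lambda_0=0$, $\lambda_{n+1}=\infty$. The open set
$N_i=\{\lambda_i<\lambda_{i+1}\}$ contains all points of kernel rank $i$. Over
$N_i$ let $K_i$ be the sum of the eigenspaces of $\lambda_1,\dots,\lambda_i$, and
put $K_i'=K_i^\perp$, $Q_i'=df(K_i')$, $Q_i=(Q_i')^\perp$. Then $K_i$ and $Q_i$
have ranks $i$ and $i+\ell$, and $df(K_i)\subset Q_i$. Reductions over $N_i$ refer
to these splittings. They are defined for all $g$ which are $C^1$-close to $f$. If
the kernel rank is $\le\kappa$, we fix compact sets $C_i\subset N_i$ $(i\le\kappa)$
which cover $N$.

\section{Lemmas}

The first lemma realizes a formal solution along a simplex transverse to the
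kernel. Fix $R\ge s\ge1$ and a compact set $A$. A \emph{formal solution} is a pair
$(g,t)$, where $t$ is a continuous section of $J^R(TN,f^*TP)$ over $A$ with
$\pi_st=j^sg$ and $\tau(t)<R$ everywhere. It is \emph{holonomic} on $D\subset A$ if
$t=j^Rg$ on $D$.

\begin{lemma}\label{simplex}
Let $\sigma\subset A\cap N_i$ be a smoothly embedded closed simplex with
$T\sigma\cap K_i=0$. Let $(g,t)$ be a formal solution, holonomic on a compact set
$D$, with $g$ sufficiently $C^1$-close to $f$. Then there is a formal solution
$(\tilde g,\tilde t)$, holonomic on $D\cup\sigma$, with $\tilde g$ arbitrarily
$C^s$-close to $g$.
\end{lemma}

\begin{proof}
The condition $\tau<R$ is open. So we may assume that the tail $t-j^Rg$ is the
restriction of a smooth section of tails which vanishes near $D$. Enlarge $\sigma$
slightly to an open disk $\sigma^+$. For $x\in\sigma^+$ put
\[
h_x=j^R\rho(t(x))-j^R\rho(g_x)\in T^{s,R}(K_{i,x},Q_{i,x}).
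\]
Let $\psi_x$ be the germ $\psi$ used in the reduction of $g_x$. Its derivative at
$0$ is small, because it vanishes when $g=f$. Hence
$\iota(x,v)=\exp_x(v,\psi_x(v))$ embeds a neighborhood of $\sigma$ in the total
space of $K_i|\sigma^+$. On the image of $\iota$ define
\[
g'(\iota(x,v))=\exp_{f(x)}\bigl(\exp_{f(x)}^{-1}g(\iota(x,v))+h_x(v)\bigr).
\]
Write $g'=\exp_g\xi$, where $\xi$ is a section of $g^*TP$. Extend $\xi$ to a
neighborhood of $\sigma$ by means of a trivialization and a smooth retraction onto
the image of $\iota$. The $s$-jet of $\xi$ vanishes on $\sigma$, and $\xi$ vanishes
near $D\cap\sigma$.

Let $\beta_\varepsilon$ be a function equal to $1$ near $\sigma$ and supported in
the $\varepsilon$-neighborhood of $\sigma$, with $j$-th derivatives
$O(\varepsilon^{-j})$. Put $\tilde g=\exp_g(\beta_\varepsilon\xi)$. As
$\varepsilon\to0$ we have $\tilde g\to g$ in the $C^s$-topology, and $\tilde g=g$
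near $D$ for small $\varepsilon$. The section $t'=j^R\tilde g|\sigma$ does not
depend on $\varepsilon$, and $\pi_st'=j^sg$. For $x\in\sigma$ the $Q_i'$-component
of $\tilde g_x$ still vanishes on the graph of $\psi_x$. Therefore
$\rho(\tilde g_x)=\rho(g_x)+h_x$, that is, $j^R\rho(t')=j^R\rho(t)$.

Over $\sigma$ put
\[
u_\lambda=(1-\lambda)t+\lambda t',\qquad
t_\lambda=u_\lambda+\bigl(j^R\rho(t)-j^R\rho(u_\lambda)\bigr)\circ\pr_{K_i}.
\]
This is a homotopy from $t$ to $t'$, constant near $D$, with constant $s$-jet. By
(\ref{add}) the reduced $R$-jet is constant too, so $\tau(t_\lambda)<R$. Extend the
homotopy continuously over $A$, keeping it constant on $D$ and keeping the $s$-jet,
and cut it off in a small neighborhood of $\sigma$. We obtain a formal solution
$(g,t'')$ with $t''=t$ on $D$ and $t''=t'$ on $\sigma$. For small $\varepsilon$ the
section $\tilde t=t''+j^s\tilde g-j^sg$ has $\tau<R$ on the compact set $A$, and it
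equals $j^R\tilde g$ on $D\cup\sigma$.
\end{proof}

The second lemma needs no formal solution, but it needs coordinates. We call an
open set $U$ \emph{$i$-adapted} to $g$ if $g(U)$ lies in an open set identified
with an open subset of $T\times\R^{i+\ell}$, for some manifold $T$, and if, writing
$g=(u,y)$, there is a map $x:U\to\R^i$ such that $(u,x)$ is a local diffeomorphism.

\begin{lemma}\label{osc}
For all $i,\ell,s$ there is $R'>s$ with the following property. Let $D$ be a
compact set contained in a disjoint union of open sets which are $i$-adapted to
$g$. Then $g$ is a $C^s$-limit of maps with $\tau<R'$ on $D$. These maps are
obtained by changing only the components $y$, on a compact subset of the union.
\end{lemma}

\begin{proof}
Let $Z\subset T^{s,R'}(\R^i,\R^{i+\ell})$ be the closure of the projection of
$B^{R'}$. It is semialgebraic, of codimension at least
$\operatorname{codim}B^{R'}-\dim J^s$. By (F2) we can choose $R'$ so that this
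exceeds $i$. The transversality theorem on the torus $\R^i/\Z^i$ gives a periodic
map $H:\R^i\to\R^{i+\ell}$ whose Taylor tails form a compact set disjoint from $Z$.

Let $\beta$ be equal to $1$ near $D$, with compact support in the union. Replace
$y$ by
\[
y+\delta\,\beta\,H(\lambda x),\qquad\delta=\lambda^{-s-1/2}.
\]
The change tends to $0$ in the $C^s$-topology as $\lambda\to\infty$. Consider a
point of $D$ with local coordinates $(u_0,x_0)$. After rescaling source and target,
the reduction of the new germ is
\[
v\longmapsto\delta^{-1}\bigl(y(u_0,x_0+v/\lambda)-y(u_0,x_0)\bigr)
+H(\lambda x_0+v)-H(\lambda x_0).
\]
The terms of degree $j>s$ in the first summand are $O(\lambda^{s+1/2-j})$,
uniformly on $D$. So for large $\lambda$ the tail of this germ is not in $Z$. Hence
its jet is not in $B^{R'}$, however large the terms of degree $\le s$ may be.
\end{proof}

\section{Proofs of Theorems \ref{hp} and \ref{fam}}

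We use the jiggling lemma ([Th]; see also [FPT]). Given a smooth field $K$ of
$i$-planes on an $n$-manifold and a compact set, any smooth triangulation can be
subdivided and slightly perturbed so that, near the compact set, every simplex
$\sigma$ of dimension $\le n-i$ satisfies $T\sigma\cap K=0$.

\begin{proof}[Proof of Theorem \ref{hp}]
The rank of $f$ on $N_i$ is at least $n-i$, so $N_i$ is covered by open sets which
are $i$-adapted to $f$. After a slight shrinking they are $i$-adapted to all maps
$C^1$-close to $f$. Choose a finite subcomplex $L_i\supset C_i$ of a triangulation
of $N_i$, jiggled with respect to $K_i$, such that each simplex of $L_i$ lies in
one of these sets. Let $A$ be the union of the skeleta $L_i^{(n-i)}$ for
$i\le\kappa$.

Start with the formal solution $(f,t)$ and apply Lemma \ref{simplex} to the
simplices of these skeleta one after another. The lemma does not require them to
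form a complex. We get a map, arbitrarily $C^s$-close to $f$, with $\tau<R$ on $A$.

We now treat the pairs $(i,j)$ with $n-i<j\le n$ in lexicographic order. Suppose
that the current map $g$ has $\tau<R_0$, where $R_0\ge R$, on the compact set
treated so far. This set contains $L_i^{(j-1)}$. By openness we can write
$L_i^{(j)}=D\cup D'$ with $D$, $D'$ compact, so that $\tau<R_0$ on $D'$ and $D$
lies in the interiors of the $j$-simplices. Then $D$ lies in a disjoint union of
$i$-adapted sets. Apply Lemma \ref{osc} with $R_0$ in place of $s$. The new map has
$\tau<R'$ on $D$. As it is $C^{R_0}$-close to $g$, it still has $\tau<R_0$ on $D'$
and on the set treated before.

There are at most $\kappa(\kappa+1)/2$ steps, and in each of them $R'$ can be
chosen to depend only on $R_0$, $\kappa$ and $\ell$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fam}]
The manifold $M$ is covered by $k+1$ open sets, each a disjoint union of coordinate
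domains, and $P$ is covered by $l+1$ such sets. Intersect the preimages of these
sets under the projection $T\times M\to M$ and under $F$. This covers $T\times M$
by $(k+1)(l+1)$ open sets, each a disjoint union of sets which are $k$-adapted to
the map $(t,x)\mapsto(t,F(t,x))$, with $u=t$. Shrink this cover to a compact one.
Apply Lemma \ref{osc} to its members in turn, each time with the previous $R'$ in
place of $s$. The component $t$ is never changed, so the result is a family $G$.
The reductions of its germs are the germs of the maps $G_t$.
\end{proof}

\section{Reduction of structure groups}

Let a compact Lie group $H$ act orthogonally on $U$ with $U^H=0$. By the slice
theorem the unit sphere $S(U)$ is covered by finitely many invariant open sets
which map equivariantly to orbits $H/H_1,\dots,H/H_m$, where $H_a\ne H$. This has
the following consequence.

(R) If the $S(U)$-bundle associated with a principal $H$-bundle over $X$ has a
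section, then $X$ is covered by open sets $X_1,\dots,X_m$ such that the structure
group reduces to $H_a$ over $X_a$. The list $H_1,\dots,H_m$ depends only on $U$.

\begin{lemma}\label{tel}
If $H$ is not prime-toral, there is a representation $U$ with $U^H=0$ such that
every associated $S(U)$-bundle over a manifold has a section.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus and $N(T)$ its normalizer. The finite group $N(T)/T$ is
not trivial, since $H$ is not a torus. For a prime $q$ dividing its order, let
$\Gamma_q\subset N(T)$ be the preimage of a Sylow $q$-subgroup. It is prime-toral,
so $\Gamma_q\ne H$. Counting the fixed points of $T$, we find that the Euler
characteristic $\chi(H/\Gamma_q)$ equals $[N(T):\Gamma_q]$. These numbers have no
common divisor. So there are finitely many primes $q_j$, with repetitions, and
signs $\varepsilon_j$ with
\[
\textstyle\sum_j\varepsilon_j\,\chi(H/\Gamma_{q_j})=1.
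\]

Every closed subgroup is the isotropy group of a vector in some representation.
Hence there is a unitary representation $U_0$ with $U_0^H=0$ in which each
$\Gamma_q$ is the isotropy group of a unit vector $v$. The group $\Gamma_q$ has
only finitely many fixed points on the orbit of $v$. So the circle of unit complex
multiples of $v$ meets infinitely many orbits, and $\sqrt{-1}\,v$ is normal to the
orbit. We can therefore choose distinct orbits $O_j\cong H/\Gamma_{q_j}$ in
$S=S(U_0)$ whose normal bundles split off an invariant trivial line.

Take disjoint invariant tubes around the $O_j$. Let $\xi$ be an invariant vector
field on $S$ which, in the tube around $O_j$, is the fiberwise linear field
$-(\varepsilon_j\oplus id)$. Let $a$ be an invariant function equal to $1$ near the
$O_j$ and to $-1$ outside the tubes. The equivariant map
\[
\varphi:S\to S,\qquad\varphi(x)=\frac{a(x)x+\xi(x)}{|a(x)x+\xi(x)|},
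\]
has the fixed set $\bigcup O_j$. Each $O_j$ is a nondegenerate fixed manifold of
index $\varepsilon_j\chi(O_j)$. Thus the Lefschetz number of $\varphi$ is $1$.
Since $\dim S$ is odd, $\deg\varphi=0$.

It follows that the mapping telescope $E$ of $\varphi$ is contractible, and every
associated $E$-bundle over a manifold has a section. Finally, $E$ maps
equivariantly to $S(U_0\oplus U_0)$. On the even cylinders use
$(x,t)\mapsto(\sqrt{1-t}\,x,\sqrt t\,\varphi(x))$, and on the odd ones use the same
formula with the summands interchanged. We take $U=U_0\oplus U_0$.
\end{proof}

In the rest of this section $\Omega$ satisfies (S), $s\ge r$, and $V$, $W$ are
orthogonal representations with $\dim W-\dim V=\ell$.

\begin{lemma}\label{tail}
If $\Gamma$ is prime-toral, there are $R>s$ and an equivariant tail
$h\in T^{s,R}(V,W)$ such that $\tau(z+h)<R$ for all equivariant $z\in J^s(V,W)$
lying in $\Omega$.
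\end{lemma}

\begin{proof}
Let $F^R\subset J^R(V,W)$ be the subspace of equivariant jets. Let $Z^R\subset F^R$
be the Zariski closure of the set of jets in $F^R\cap B^R$ which lie in $\Omega$.
By (F1) we have $Z^R\subset B^R$ and $\pi_R(Z^{R+1})\subset Z^R$. So the
codimension of $Z^R$ in $F^R$ does not decrease with $R$.

Suppose that it has a constant finite value $m$ for all large $R$. Then every
irreducible component of $Z^{R+1}$ of codimension $m$ is the full preimage of such
a component of $Z^R$. There are finitely many of these. Hence some $Z^R$ has a
component whose full preimage in $F^{R'}$ lies in $B^{R'}$ for all $R'\ge R$. By
the definition of $Z^R$, this component contains a jet lying in $\Omega$. That jet
has no equivariant finite extension, which contradicts (S).

Thus the codimension of $Z^R$ exceeds $\dim F^s$ for some $R>s$. The projection of
$Z^R$ to the space of equivariant tails is then not surjective. Take $h$ outside
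its image.
\end{proof}

\begin{proposition}\label{lift}
For every compact Lie group $H$ and all $V$, $W$, $s$ there is $R\ge s$ with the
following property. For any principal $H$-bundle over any manifold $X$, each
continuous section $z$ of the associated bundle $J^s(V,W)$ with values in $\Omega$
lifts to a section of $J^R(V,W)$ with $\tau<R$ everywhere.
\end{proposition}

\begin{proof}
We use induction on the dimension and the number of components of $H$. So the
assertion holds for all proper closed subgroups and all $s$.

We first describe a patching step. Let $z_0$ be a lift of $z$ to $J^{R_0}$, with
$\tau<R_0$ outside a closed set $D$. Suppose that $D$ is covered by open sets
$X_1,\dots,X_m$ as in (R). Choose closed sets $D_a\subset X_a$ covering $D$. Given
a lift $z_{a-1}$ to $J^{R_{a-1}}$, the assertion for $H_a$ provides a number $R_a$
and a section $h_a$ of $T^{R_{a-1},R_a}$ over $X_a$ with
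$\tau(z_{a-1}+h_a)<R_a$. Put $z_a=z_{a-1}+\beta_ah_a$, where $\beta_a=1$ on $D_a$
and $\beta_a$ is supported in $X_a$. By (F1), the inequality $\tau<R_{a-1}$
persists wherever it held. Therefore $\tau(z_m)<R_m$ on $X$. The number $R_m$
depends only on $R_0$, $V$, $W$ and the list $H_1,\dots,H_m$.

If $H$ is not prime-toral, apply this step to $z_0=z$ and $D=X$, using Lemma
\ref{tel} and (R).

Let $H$ be prime-toral, and take $R_0$ and $h$ from Lemma \ref{tail}. Since $h$ is
equivariant, $z_0=z+h$ is a well-defined section. Let $D$ be the closed set where
$\tau(z_0)\ge R_0$, and let $U$ be the invariant complement of the fixed subspace
of $J^s(V,W)$. By the choice of $h$, the $U$-component of $z$ does not vanish on
$D$. So either $D$ is empty, which is the case for the trivial group, or (R)
applies over a neighborhood of $D$. The patching step completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

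\begin{proof}[Proof that $(\mathrm S)$ implies $(\mathrm A)$]
We may assume $s\ge r$. Let $f$ be an $\Omega$-map, and let $\kappa$ bound the
kernel rank on $\Omega$. Starting from $t=j^sf$, we treat the sets $C_i$
$(i\le\kappa)$ in turn. Let $t$ be a lift of $j^sf$ to $J^{R_0}$, with $\tau<R_0$
on the sets already treated. Apply Proposition \ref{lift}, with
$H=O(i)\times O(i+\ell)$, to the section $j^{R_0}\rho(t)$ over $N_i$. We obtain a
lift $z$ to $J^{R_1}(K_i,Q_i)$ with $\tau<R_1$. Replace $t$ by
\[
t+\beta\cdot\bigl(z-j^{R_1}\rho(t)\bigr)\circ\pr_{K_i},
\]
where $\beta=1$ on $C_i$ and $\beta$ is supported in $N_i$. This does not change
the $R_0$-jet, and by (\ref{add}) it gives $\tau<R_1$ on $C_i$. After at most
$\kappa+1$ steps we have a lift to $J^R$ with $\tau<R$ on $N$, where $R$ depends
only on $\Omega$ and $s$. Theorem \ref{hp} now gives (A).
\end{proof}

For the converse we need the Segal conjecture [Ca] in the following form [AHJM].
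Let $\Gamma$ be a finite group, $I$ the augmentation ideal of its Burnside ring and
$U$ a representation. Write $\pi^U(X)$ for the group of equivariant stable maps
$X_+\to S^U$. Then the natural map from $\{\pi^U(pt)/I^m\pi^U(pt)\}_m$ to
$\{\pi^U(E\Gamma^{(m)})\}_m$ is an isomorphism of pro-groups. Here $E\Gamma^{(m)}$
are the finite skeleta of $E\Gamma$.

\begin{lemma}\label{bu}
Let $\Gamma$ be a finite $q$-group, $q$ a prime, and let $U^\Gamma=0$. There is a
closed manifold $E$ with a free $\Gamma$-action which has the following property.
For any $j\ge0$, every equivariant map
\[
(\varphi_1,\varphi_2):E\times D^j\to U\oplus\R^j
\]
with $|\varphi_2(x,w)-w|<1$ everywhere has a zero. Here $\Gamma$ acts trivially on
$\R^j$ and on its unit disk $D^j$.
\end{lemma}

\begin{proof}
Let $e\in\pi^U(pt)$ be the Euler class, that is, the inclusion $S^0\subset S^U$.
The degree on the $\Gamma$-fixed points is a homomorphism $\pi^U(pt)\to\Z$. It
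sends $e$ to $1$. It sends $I\pi^U(pt)$ into $q\Z$, because
$|X^\Gamma|\equiv|X|$ mod $q$ for finite $\Gamma$-sets $X$. Thus
$e\notin I\pi^U(pt)$, and $e$ is nonzero on some $E\Gamma^{(m)}$. Let $E$ be an
$m$-connected Stiefel manifold with a free $\Gamma$-action. Since $E\Gamma^{(m)}$
maps equivariantly to $E$, the class $e$ is nonzero in $\pi^U(E)$.

The given map is a map of pairs
\[
(E\times D^j,E\times\partial D^j)\to
(U\oplus\R^j,(U\oplus\R^j)\setminus\{0\}).
\]
As such it is linearly homotopic to $(x,w)\mapsto(0,w)$, which represents the
$j$-fold suspension of $e$. So it cannot avoid $0$.
\end{proof}

\begin{proof}[Proof that $(\mathrm A)$ implies $(\mathrm S)$]
Suppose that (S) fails for $\Gamma$, $V$, $W$ and a jet of order $s\ge r$. As
before, $F^R$ denotes the space of $\Gamma$-equivariant $R$-jets. Let
$Z\subset F^s$ be the set of jets without an equivariant finite extension. It is
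algebraic, being defined by the conditions $z+h\in B^R$ for all $R>s$ and all
equivariant tails $h$. It meets the open set $\Omega$, and it is a submanifold near
each point of a dense subset. Hence, in some open subset of $F^s$ which meets $Z$
and lies in $\Omega$, we have $Z=\theta^{-1}(0)$ for a submersion $\theta$ into
$\R^j$. After rescaling $\theta$, choose in this open set a smooth family of jets
$z_w$, defined for $w$ near $D^j$, with $\theta(z_w)=w$.

Assume (A), let $c$ be the number given for $s$, and fix $R>\max(c,s)$. For a
suitable prime $q$, the group $\Gamma$ contains an increasing sequence of finite
$q$-subgroups with dense union. So one of them, say $\Gamma'$, has exactly the
fixed subspace $F^R$ in $J^R(V,W)$. Write $J^R(V,W)=F^R\oplus U$ invariantly, and
take $E$ from Lemma \ref{bu} for $\Gamma'$ and $U$. Consider the map
\[
f:(E\times_{\Gamma'}V)\times\R^j\to(E\times_{\Gamma'}W)\times\R^j,\qquad
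f([x,v],w)=([x,z_w(v)],w),
\]
defined for $w$ near $D^j$. At the points of $X=(E/\Gamma')\times D^j$ its
reductions are the $z_w$. So $f$ is an $\Omega$-map on a compact manifold $N$ which
is a neighborhood of $X$.

Let $g$ be $C^s$-close to $f$, with $\tau(g)\le c$. A point $(x,w)\in E\times D^j$
determines local trivializations of the two flat bundles. Restrict $g$ to the level
set of its base component through $([x,0],w)$. This level set is a graph over $V$,
so we obtain a reduction of $g$, which is a germ $V\to W$. Its $R$-jet defines a
continuous $\Gamma'$-map
\[
\zeta=(\zeta_F,\zeta_U):E\times D^j\to F^R\oplus U
\]
with $\tau(\zeta)<R$ and with $\pi_s\zeta(x,w)$ close to $z_w$. Apply Lemma
\ref{bu} to $\varphi_1=\zeta_U$ and $\varphi_2=\theta\circ\pi_s\circ\zeta_F$. At a
common zero, $\zeta$ is a $\Gamma$-equivariant finite germ whose $s$-jet lies in
$Z$. This contradicts the definition of $Z$.
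\end{proof}

\section{Proof of Theorem \ref{board}}

Clearly (1) implies (2).

\begin{proof}[Proof that $(3)$ implies $(1)$]
In the first case $\tau$ is bounded on $\Omega^I$. In the second case $d$ is even,
and we verify (S). Let $z\in\Omega^{(d,2,1)}$ be a singular $\Gamma$-equivariant
$s$-jet; we may assume $s\ge3$. Its reduction is an equivariant function of $d$
variables, with values in a line on which $\Gamma$ acts by a character $\chi$.

Let $K_0$ be the kernel of the Hessian and $K_1$ its orthogonal complement.
Restrict the function to the set where its derivatives along $K_1$ vanish. This
gives an equivariant function $\gamma$ on $K_0$, and $\tau(\gamma)=\tau(z)$ by the
splitting lemma. Adding to $z$ a series on $K_0$ of order $>s$ adds the same series
to $\gamma$. It is therefore enough to find an equivariant finite function on $K_0$
with the $s$-jet $j^s\gamma$. There is nothing to do if $K_0=0$.

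Let $\dim K_0=1$, with coordinate $t$. The Hessian on $K_1$ has odd rank, so it is
not equivalent to its negative. Hence $\chi$ is trivial, and $j^s\gamma+t^{2s}$ is
as required.

Let $\dim K_0=2$. The cubic part $\gamma_3$ is nonzero, since the third entry of
the symbol is $\le1$. No nonzero cubic is invariant under $SO(2)$, so the image of
$\Gamma$ in $O(2)$ is finite. Thus $\operatorname{Re}\zeta^{2m}$ is invariant for
some $m\ge1$ and some isometric complex coordinate $\zeta$ on $K_0$. Let $h_0$ be
the product of the distinct real linear factors of $\gamma_3$ of odd multiplicity.
The group $\Gamma$ permutes the corresponding lines, so it preserves $h_0$ up to
sign. As $\gamma_3/h_0$ is semidefinite and nonzero, that sign is $\chi$. Hence
\[
h=h_0\prod_{a=2}^{s+1}\bigl(\operatorname{Re}\zeta^{2m}-a|\zeta|^{2m}\bigr)
\]
is an equivariant form of degree $>s$. The factor with index $a$ vanishes where
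$(\zeta/\bar\zeta)^m=a\pm\sqrt{a^2-1}$. These are $2m$ distinct nonreal lines, and
they are different for different $a$. So $h$ has no multiple factor. Then the
polynomial $j^s\gamma+h$ has no multiple factor either, and it is finite by (F3).
\end{proof}

The remaining implication uses the following description of finite germs with a
circle of symmetries.

\begin{lemma}\label{circle}
Let the circle act orthogonally on $V$ and $W$, where $\dim V>\dim W>0$. Let
$\eta:V\to W$ be an equivariant finite polynomial germ with $d\eta_0=0$. Then
either $V$ and $W$ have the same nontrivial summands, or $W$ is a trivial line. In
the latter case, if $V$ has no nonzero fixed vector, the Hessian of $\eta$ is
nondegenerate.
\end{lemma}

\begin{proof}
We complexify and use (F3). Let $V_\nu$ be the weight spaces, let $V_+$ and $V_-$
be the sums of those of positive and of negative weight, and use the same notation
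for $W$. The weights $\nu$ and $-\nu$ have equal multiplicities. Put $v=\dim V_+$
and $w=\dim W_+$.

Let $v\le w$. Then $\dim V_0>\dim W_0$. Since $\eta(V_0)\subset W_0$, there are
zeros $x\ne0$ of $\eta$ in $V_0$ arbitrarily near $0$. There $d\eta_x$ is
equivariant and surjective, so $\dim V_\nu\ge\dim W_\nu$ for all $\nu$. As
$v\le w$, equality holds for $\nu\ne0$.

Let $v>w$, and let $\mu$ be the largest weight of $V$. Since
$\eta(V_+)\subset W_+$, there are zeros $x\ne0$ of $\eta$ in $V_+$ near $0$. For
$x\in V_+$ the map $d\eta_x$ strictly raises weights, because $d\eta_0=0$. Its
surjectivity shows that all weights of $W$ exceed $-\mu$, and hence are less than
$\mu$. Therefore $\eta$ vanishes on $V_\mu$. For $x\in V_\mu$ the map $d\eta_x$
raises weights by at least $\mu$. So $W_-=0$, and $W=W_0$.

Now $\eta$ vanishes on $V_+$, and for $x\in V_+$ the map $d\eta_x$ factors through
$V_-$. It is a $(\dim W)\times v$ matrix of functions on $V_+\cong\C^v$, and near
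$0$ it fails to be surjective exactly at $0$. Such a degeneracy locus has
codimension at most $v-\dim W+1$. Hence $\dim W=1$.

Suppose finally that $V_0=0$ and that the Hessian pairing of $V_\nu$ with
$V_{-\nu}$ is degenerate for some $\nu>0$. Let $x$ lie in
$V_{\ge\nu}=\bigoplus_{\nu'\ge\nu}V_{\nu'}$. Then $d\eta_x$ vanishes on all weight
spaces of weight $>-\nu$. On $V_{-\nu}$ it is the Hessian pairing with the
$V_\nu$-component of $x$. So the critical points of $\eta$ in $V_{\ge\nu}$ are
defined by fewer than $\dim V_{\ge\nu}$ equations. They are zeros of $\eta$, and
this contradicts (F3).
\end{proof}

Let $d=2e$ be even. For a map $g:N\to P$, let $p_j$ be the rational Pontryagin
classes of $TN-g^*TP$, and let $\QQ^w$ be the orientation system of this virtual
bundle. Regard $p_1,\dots,p_e$ as the elementary symmetric functions of
$x_1^2,\dots,x_e^2$, and write
\[
\prod_{\pm,\dots,\pm}\bigl(T-(\pm x_1^2\pm\dots\pm x_e^2)\bigr)
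=\Delta-T^2\Psi(T^2).
\]
Here $\Delta$ and the coefficients of $\Psi$ are polynomials in $p_1,\dots,p_e$,
and the polynomial $\Delta$ is not zero.

\begin{lemma}\label{pont}
Let $d=2e$. For every $c$ there is a number $M$, independent of $n$, such that
$\tau(g)\le c$ and $H^*(N;\QQ^w)=0$ imply $p_e^{2M+1}\Delta=0$.
\end{lemma}

\begin{proof}
Put $R=c+2$ and $G_i=O(i)\times O(i+\ell)$. The cokernel rank of a germ is at most
$\tau$, so the kernel ranks $i$ of $g$ satisfy $d-1\le i\le d-1+c$. Let
$Y_i\subset J^R(\R^i,\R^{i+\ell})$ be the set of jets such that the universal class
$p_e$ vanishes on the classifying space of their isotropy group in $G_i$. It is
open by the slice theorem. The $G_i$-manifold $Y_i$ is an equivariant cell complex
of finite dimension, and $p_e$ vanishes on each orbit. Hence $p_e$ is nilpotent in
$H^*_{G_i}(Y_i;\QQ)$.

Consider a finite jet with zero linear part which is not a fold. Then $p_e$
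vanishes on every circle in its isotropy group. This follows from Lemma
\ref{circle} if the target is nonzero. If the target is zero, it holds because the
source has dimension $2e-1$. Rational cohomology of classifying spaces of compact
groups is detected on circles, so the jet lies in $Y_i$.

Form the sets $N_i$ for the map $g$. Let $O$ be the union, over the above values of
$i$, of the open sets $\{x\in N_i:j^R\rho(g_x)\in Y_i\}$. It contains all points
which are not folds. Moreover $p_e^M$ vanishes on $O$, for a number $M$ depending
only on $c$ and $d$. Let $O'\subset N_d$ be the open set where the quadratic part
of $\rho(g_x)$ is nondegenerate. Then $N=O\cup O'$, and $p_e^M$ lifts to a class
\[
u\in H^*(N,O;\QQ)=H^*(O',O'\cap O;\QQ).
\]

Over $O'$ we have $TN-g^*TP=K-Q$, where $K=K_d$ carries a nondegenerate quadratic
form with values in the line bundle $Q=Q_d$. An orientation of $Q$ splits $K$ into
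positive and negative parts $K_\pm$. Thus $\delta=p_1(K_+)-p_1(K_-)$ is a class
twisted by the orientations of $Q$. The Euler class $\epsilon$ of $K$ is twisted by
the orientations of $K$, and $\epsilon^2=p_e$. On components where the ranks of
$K_\pm$ are odd, $\epsilon=0$. On the other components the splitting principle
gives $\Delta=\delta^2\Psi(\delta^2)$. Consequently
\[
p_e\Delta=a\,a'\quad\text{on }O',\qquad\text{where }a=\epsilon\delta,\quad
a'=\epsilon\delta\,\Psi(\delta^2).
\]
Both $a$ and $a'$ have coefficients in $\QQ^w$. The images of $ua$ and $ua'$ in
$H^*(N;\QQ^w)$ have the product $p_e^{2M+1}\Delta$. They vanish by assumption.
\end{proof}

\begin{proof}[Proof that $(2)$ implies $(3)$]
We assume that (3) fails and construct, for each $c$, an $\Omega^I$-map which is
not homotopic to any map with $\tau\le c$.

\emph{Case 1: $d=2e$ is even.} Then $n-p$ is positive and odd, and $\Omega^I$
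contains the folds and the germs with symbol $(d,2,2,0)$. Let
$X=(\C P^m)^e\times(\R/\pi\Z)$, with tautological line bundles $L_1,\dots,L_e$. Let
$P$ be the total space of the M\"obius line bundle over $X$. Choose distinct points
$t_1,\dots,t_e$ in $[0,\pi)$. The formula
\[
f(\zeta_1,\dots,\zeta_e)=\sum_{j=1}^e
\bigl(\cos(t-t_j)\,|\zeta_j|^2+\sin(t-t_j)\,|\zeta_j|^4\bigr)
\]
changes sign under $t\mapsto t+\pi$. It therefore defines a fiberwise map
$L_1\oplus\dots\oplus L_e\to P$ over $X$. Its germs along the zero section are
folds or have the symbol $(d,2,2,0)$. So $f$ is an $\Omega^I$-map on a small disk
bundle $N$.

For any map homotopic to $f$, the system $\QQ^w$ is that of the M\"obius bundle,
and hence $H^*(N;\QQ^w)=0$. The total Pontryagin class is $\prod(1+x_j^2)$ with
$x_j=c_1(L_j)$. So $p_e^{2M+1}\Delta\ne0$ for large $m$, and Lemma \ref{pont} gives
$\tau>c$.

\emph{Case 2: $d=2e+1$ is odd.} Then $\Omega^I\supset\Omega^{(d,1)}$. Let
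$k>\max(c,1)$, and let $\Sigma$ be the Boardman manifold with the symbol
$(d,1,\dots,1)$ of length $k$. It is Zariski closed in the Zariski open set
$\Omega^{(d,1)}$. Its Zariski closure is invariant and lies in $B^k$. Like every
real algebraic set, this closure has a fundamental class mod $2$ [BH]. For a map
$g$, the pullback of the dual class by $j^kg$ depends only on the homotopy class of
$g$. It vanishes if $\tau(g)<k$.

Let $X=\R P^m\times\R P^m$, with tautological line bundles $\alpha$, $\chi$ and
their classes $a$, $b$. Let $N$ be the disk bundle of
$\R\oplus\alpha^{\oplus e}\oplus(\alpha\otimes\chi)^{\oplus e}$, with fiber
coordinates $(t,x,y)$. Let $P$ be the total space of $\chi^{\oplus l}$, where
$l=d+\ell$. Note that $l=1$ if $e>0$. Consider the fiberwise map
\[
f(t,x,y)=\sum_{i=1}^ex_iy_i+\lambda(x,y)+\sum_{j=1}^k\sigma_jt^j,
\]
where $\lambda$ is a fiberwise linear map and the $\sigma_j$ are sections of
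$\chi^{\oplus l}$. Choose $(\lambda,\sigma_1,\dots,\sigma_k)$ transverse to the
zero section. Then $f$ is an $\Omega^{(d,1)}$-map. Along $X$ its jet meets $\Sigma$
transversely, exactly where $\lambda$ and all $\sigma_j$ vanish. The dual class is
therefore $(a+b)^eb^{e+kl}$, and this is nonzero for large $m$.
\end{proof}

\section{Proof of Theorem \ref{ade}}

\begin{proof}
(1) We may assume $s\ge5$. Consider the set of $5$-jets consisting of
$\Omega^{(d,2,0)}$ and the jets of types $E_6$, $E_7$, $E_8$. It is open and lies
in $\Omega^{(d,2,1)}$ (see [An1, Section 3]). By Theorem \ref{board} the given map
is a $C^s$-limit of maps with $\tau\le c$, and close approximations have their
$5$-jets in this set. A singular germ of $\Omega^{(d,2,0)}$ with $\tau=k<\infty$
has contact type $A_k$ or $D_k$. A further $C^\infty$-small perturbation makes the
jet transverse to the finitely many orbits concerned.

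(2) We may assume that $N$ and $P$ are connected. Let $S\subset N$ be the compact
set of points of type $D$. Over $S$ we have the kernel $K_0$ of the Hessian, of
rank $2$, the cokernel line bundle $Q$, and the intrinsic cubic form $\gamma_3$ on
$K_0$ with values in $Q$. This form is nowhere the cube of a linear form. Using
local isometries $K_0\cong\C$ and $Q\cong\R$, write
\[
\gamma_3=\operatorname{Re}(a\zeta^3+b\zeta^2\bar\zeta),\qquad
\gamma_3'=\operatorname{Re}\Bigl(\Bigl(a-\frac{b^3}{3|b|^2}\Bigr)\zeta^3\Bigr),
\]
where the fraction is read as $0$ if $b=0$. The form $\gamma_3'$ is continuous and
does not depend on the isometries. The cube of $\operatorname{Re}(w\zeta)$ has
$a=w^3/4$ and $b=3|w|^2w/4$. So the cubes are exactly the forms with
$a=b^3/(3|b|^2)$. Hence $\gamma_3'$ is nowhere zero, and it has three distinct real
roots.

Extend $\gamma_3'-\gamma_3$ to a section of $\mathrm{Hom}(S^3TN,f^*TP)$ over $N$,
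and add it to $j^3f$. The $2$-jet is unchanged. So the new section has type $D_4$
on $S$ and lies in $\Omega^{(d,1)}$ elsewhere. Regard it as a section of
$J^{p+1}(N,P)$. After a small perturbation it avoids the Boardman manifold with the
symbol $(d,1,\dots,1)$ of length $p+1$, whose codimension is $n+1$. It then
consists of regular jets and jets of types $A_k$ and $D_4$.

By [An1, Theorem 0.1], for $n\ge p\ge2$, a section of an open set which consists of
the regular jets and of strata of types $A$, $D$, $E$, including $A_1$, is
homotopic to the jet of a map with only these singularities. Applied to our
section, this gives the required map.
\end{proof}

\end{document}
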